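\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{citethm}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\wt}{\widetilde}
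\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{Long Rubber Bands and Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D.~Thurston characterized hyperbolic post-critically finite rational maps by an elastic graph that becomes looser under pull-back. We remove the hyperbolicity hypothesis. A branched self-cover of the sphere is equivalent to a rational map other than a Latt\`es map if and only if a suitable finite family of elastic graphs becomes looser. Equivalently, every taut rubber band of some fixed length loses energy. The second condition is a finite check in a Fuchsian group, and for a suitable generating set it needs no iteration. Both criteria cover maps whose Julia set is the whole sphere. We also show that a single graph suffices exactly when there is a periodic critical point.
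\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We compare three properties that a branched self-cover of the sphere may have:
\begin{itemize}
\item it is equivalent to a rational map;
\item pulling back by it loosens networks of rubber bands;
\item pulling back by it loosens each single, long rubber band.
\end{itemize}
W.~Thurston characterized the first property by the absence of an obstruction \cite{DH}. D.~Thurston characterized it by the presence of a certificate of the second kind, provided that every post-critical cycle contains a branch point \cite{T16,T20}. He asked for an extension to all branched self-covers \cite[Problem 8.22]{T16}. We give one, by way of the third property.

\subsection{Detecting rational maps}

Throughout, $f\colon(S^2,P)\to(S^2,P)$ is a \emph{branched self-cover}: an orientation-preserving branched covering of degree $d\ge2$, with a finite forward-invariant set $P$ containing the critical values. Equivalence is generated by conjugacy and homotopy relative to $P$. We assume $\abs P\ge3$, since otherwise $f$ is equivalent to $z^{\pm d}$.

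An elastic graph has a positive length $\alpha(e)$ on each edge. The \emph{embedding energy} of a piecewise linear map $\psi$ between elastic graphs is
\[
\Emb(\psi)=\esssup_y\sum_{\psi(x)=y}\abs{\psi'(x)}.
\]
D.~Thurston's theorem assumes that each cycle in $P$ contains a branch point. It says that $f$ is then equivalent to a rational map if and only if, for some elastic spine $G$ of $S^2\setminus P$ and some $n$, there is a map $\psi\colon f^{-n}(G)\to G$ in the natural homotopy class with $\Emb(\psi)<1$.

In general we replace $S^2\setminus P$ by a hyperbolic orbifold with fundamental group $\Lambda$. Our elastic graphs may have cone points and need only generate $\Lambda$, and maps $f^{-n}(T)\to G$ are always taken in the natural homotopy class. Section~\ref{sec:setting} makes this precise. We need three more notions.
\begin{itemize}
\item A finite family $T_1,\dots,T_k$ of elastic graphs \emph{supports} $G$ if extremal lengths satisfy $\min_j\EL_{T_j}[c]\le\EL_G[c]$ for every weighted curve $c$. For instance, $\{G\}$ supports $G$.
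\item A loop $g\in\Lambda$ has $d^n$ lifts under $f^n$, indexed by a set $X_n$. Closing them up by fixed paths gives the \emph{sections} $g|_v\in\Lambda$, for $v\in X_n$. We write $\ell$ for word length in a finite generating set $S$.
\item The map $f$ is of \emph{Latt\`es type} if some function $\nu_0\colon S^2\to\{1,2,3,\dots\}$, equal to $1$ off a finite set, satisfies $\nu_0(f(z))=\nu_0(z)\deg_zf$ for all $z$. This can be read off from the local degrees. The rational maps of this type are the Latt\`es maps \cite{MilL}.
\end{itemize}

\begin{theorem}\label{thm:main}
For any branched self-cover $f$, the following are equivalent.
\begin{enumerate}
\item The map $f$ is equivalent to a rational map and is not of Latt\`es type.
\item There are an elastic graph $G$, a finite family $T_1,\dots,T_k$ supporting $G$, an integer $n>0$, and maps $\psi^j\colon f^{-n}(T_j)\to G$ with $\Emb(\psi^j)<1$ for all $j$.
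\item There are a finite generating set $S$ of $\Lambda$ and integers $n,L>0$ such that
\begin{equation}\label{eq:band}
\sum_{v\in X_n}\ell(g|_v)^2<L^2\qquad\text{for all $g\in\Lambda$ with $\ell(g)=L$.}
\end{equation}
\item For every $S$ and every large enough $n$, \eqref{eq:band} holds for all large enough $L$.
\item For some $S$ and $L$, \eqref{eq:band} holds with $n=1$.
\end{enumerate}
\end{theorem}

The original criterion is condition (2) for the family $\{G\}$, with $G$ a spine. One would like that family to suffice always. It does not, and the next theorem gives its exact range.

\begin{theorem}\label{thm:single}
For any branched self-cover $f$, the following are equivalent.
\begin{enumerate}
\item The map $f$ is equivalent to a rational map and has a periodic branch point.
\item There are an elastic graph $G$, an integer $n>0$, and a map $\psi\colon f^{-n}(G)\to G$ with $\Emb(\psi)<1$.
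\item The map $f$ has a periodic branch point, and for every elastic spine $G$ and every large enough $n$ there is such a map $\psi$.
\end{enumerate}
\end{theorem}

If every cycle in $P$ contains a branch point, the orbifold is $S^2\setminus P$, and Theorem~\ref{thm:single} gives back D.~Thurston's theorem.

\subsection{Long bands}

Stretch a rubber band of elastic length $1$ along a shortest word for $g$. Its energy is $\ell(g)^2$. Its $d^n$ lifts, pulled taut, have total energy $\sum_v\ell(g|_v)^2$. Thus \eqref{eq:band} says that every taut band of length $L$ loses energy.

When the Julia set is the whole sphere, short bands do not lose energy in the limit, because the squared lengths of their lifts add up to an area. This is why a single graph fails. Long bands still lose energy, because their lifts bend. We prove this in a conformal metric whose area form is invariant under $f$. In that metric a geodesic never gains energy. If it loses none, all of its lifts are geodesics of constant speed, and this forces an invariant affine structure.

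\subsection{History and prior work}

The program of \cite{T16} was completed in \cite{T19,T20}. The paper \cite{T20} announces an extension, using orbigraphs, to maps with at least one periodic branch point. It also argues that a graph-based criterion is unlikely for the remaining maps, since an inverse limit of graphs has dimension one. Theorem~\ref{thm:single} confirms both expectations for a single graph. Theorem~\ref{thm:main} shows that a finite family of graphs avoids the difficulty. Condition (5) contrasts with the examples in \cite{T20} for which no spine works with $n=1$.

Pilgrim and D.~Thurston related graph energies to conformal dimension \cite{PT}, and Nekrashevych extended this to complexes of groups \cite{N26a,N26b}. Theorem~\ref{thm:single} is close to those results, although we prove it directly. Our equivariant description of graph maps is taken from Nekrashevych \cite{N05,N14}.

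The asymptotic form of \eqref{eq:band} is the case $p=2$ of the $\ell^p$-contraction studied by Matte Bon, Nekrashevych and Zheng \cite{MNZ}. They relate it to W.~Thurston's linear map, which is the idea behind Lemma~\ref{lem:stable} and Proposition~\ref{prop:unobstructed} below. They also prove $\ell^p$-contraction for $p$ greater than the conformal dimension. That covers $p=2$ for iterated monodromy groups of rational maps whose Julia set is not the sphere. When it is the sphere, the conformal dimension is $2$, and their result stops just short. Our main new result, Proposition~\ref{prop:compact}, treats this case. Its last step, passing from rigidity at a repelling cycle to a Euclidean orbifold, is a familiar type of argument; compare \cite{Z}.

Other tests for rationality include the algorithm of \cite{BBY} and, for nearly Euclidean maps, that of \cite{FPP}. Unlike \cite{T20}, we rely on W.~Thurston's theorem to produce the rational map from a certificate.

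\subsection{Organization}

Sections~\ref{sec:examples} and~\ref{sec:setting} give examples and definitions. Section~\ref{sec:stretch} compares the certificates, using no complex analysis. Section~\ref{sec:dynamics} shows that rational maps loosen long bands. Section~\ref{sec:rational} proves the converse and both theorems.

\section{Examples}\label{sec:examples}

\begin{example}
For $z^2+i$, the post-critical cycle $\{-1+i,-i\}$ has no branch point. Small loops around it lift with degree one, so no spine of the punctured sphere has embedding energy less than $1$ \cite{T20}. Since $\infty$ is a fixed branch point, Theorem~\ref{thm:single} applies once the three finite post-critical points are made into cone points.
\end{example}

\begin{example}
For $1-2/z^4$, the critical orbits are $0\mapsto\infty\mapsto1\mapsto-1\mapsto-1$, and the orbifold has weights $(4,16,16)$. There is no periodic branch point, so by Theorem~\ref{thm:single} no single graph works at any iterate. The map is not of Latt\`es type, so it has the certificates of Theorem~\ref{thm:main}.
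\end{example}

\begin{example}
For the Latt\`es map induced by $z\mapsto kz$ on a torus, a straight band of length $L$ has $k^2$ lifts of length $L/k$. Its energy is exactly preserved. Lemma~\ref{lem:lattes} shows that no map of Latt\`es type has a certificate.
\end{example}

\section{Setting}\label{sec:setting}

\subsection{Orbifolds}

Let $P_\infty$ be the set of points of $P$ whose forward orbit contains a periodic branch point. It is non-empty exactly when $f$ has a periodic branch point. Fix weights $\nu$ with $\nu=1$ off $P$, with $\nu=\infty$ on $P_\infty$, and with $2\le\nu<\infty$ on $P\setminus P_\infty$, such that
\[
\nu(z)\deg_zf\ \text{ divides }\ \nu(f(z))\qquad\text{for all }z,
\]
and such that the orbifold $O=(S^2\setminus P_\infty,\nu)$ is hyperbolic. For instance, at $z\in P\setminus P_\infty$ we may take four times the least common multiple of the degrees $\deg_wf^n$ with $f^n(w)=z$. Our results hold for every choice of $\nu$.

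Let $\pi\colon U\to O$ be the universal cover and $\Lambda$ its deck group. A complex structure on $S^2$ identifies $U$ with the hyperbolic plane and $\Lambda$ with a Fuchsian lattice. It is cocompact exactly when $P_\infty=\emptyset$.

\subsection{Branches and sections}

We recall some covering theory; see \cite{N05}. A \emph{branch of level $n\ge0$} is a continuous map $\phi\colon U\to U$ with $f^n\pi\phi=\pi$. Branches exist by the divisibility condition, and levels add under composition. The group $\Lambda$ acts freely on the branches of level $n$ by post-composition, with $d^n$ orbits. Choose representatives $\phi_v$, for $v\in X_n$. The points $\pi\phi_v(x)$ list the preimages of $\pi(x)$ under $f^n$, with multiplicity. The equation
\[
\phi_v\circ g=g|_v\circ\phi_{v\cdot g}\qquad(g\in\Lambda)
\]
defines the sections $g|_v$ and a transitive right action of $\Lambda$ on $X_n$. We have $(gh)|_v=g|_v\,h|_{v\cdot g}$. Compositions of representatives of levels $n$ and $m$ are representatives of level $n+m$. Up to the choice of representatives, these data depend only on $\nu$ and the equivalence class of $f$.

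To a cycle of $g$ on $X_n$ of length $k$, passing through $v$, we attach the conjugacy class $\delta$ of $g^k|_v$. We call $\delta$ a \emph{lift} of $g$ of \emph{degree} $k$. The lifts are the classes of the components of the preimage under $f^n$ of a loop representing $g$. For a non-negative function $F$ on conjugacy classes, set
\[
R_nF(g)=\Bigl(\sum_{\delta\text{ lift of }g}\frac{F(\delta)^2}{\deg\delta}\Bigr)^{1/2}.
\]
Degrees multiply, so $R_{n+m}=R_nR_m$.

\begin{definition}
Let $Y$ and $Z$ be spaces with $\Lambda$-invariant pseudo-metrics. A \emph{pull-back family} of level $n$ is a family of maps $y_v\colon Y\to Z$, for $v\in X_n$, with $y_v\circ g=g|_v\circ y_{v\cdot g}$. It defines an invariant pseudo-metric on $Y$ by
\[
D_y(x,x')=\Bigl(\sum_{v\in X_n}\dist\bigl(y_v(x),y_v(x')\bigr)^2\Bigr)^{1/2}.
\]
\end{definition}

The branches $\phi_v$ form a pull-back family on $U$, and the maps $g\mapsto g|_v$ form one on $\Lambda$. Pull-back families can be composed. Replacing $\phi_v$ by $\lambda_v\phi_v$ replaces $y_v$ by $\lambda_vy_v$, which leaves $D_y$ unchanged.

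\subsection{Graphs}

An \emph{elastic graph} is a connected graph $\wt G$ with an action of $\Lambda$ and invariant edge lengths $\alpha(e)>0$. We require that there be finitely many orbits of edges, that vertex stabilizers be finite, and that no non-trivial element preserve an edge. We refer to it by its finite quotient $G$, and identify functions on $G$ with invariant functions on $\wt G$. Derivatives and integrals are taken with respect to $\alpha$.

A finite generating set gives an elastic graph, a \emph{rose}, whose cover is the Cayley graph. We call $G$ a \emph{spine} if $\wt G$ is a tree. If $P_\infty\ne\emptyset$, a spine is given by any graph in $O$ that has the cone points among its vertices and whose complementary regions are once-punctured disks.

A \emph{map} $\psi\colon f^{-n}(T)\to G$ is a pull-back family of piecewise linear maps $\psi_v\colon\wt T\to\wt G$ of level $n$. It descends to an ordinary map to $G$ from the graph $f^{-n}(T)=(X_n\times\wt T)/\Lambda$, which has $d^n$ edges over each edge of $T$. When $P=P_\infty$ and $T=G$ is a spine of $S^2\setminus P$, these are exactly the piecewise linear maps in the homotopy class used in \cite{T16}. For the descended map, put
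\[
\Fill_\psi(y)=\sum_{\psi(x)=y}\abs{\psi'(x)},\qquad
\Emb(\psi)=\esssup\Fill_\psi,\qquad
\Dir(\psi)=\int_G\Fill_\psi .
\]
For a function $h\ge0$ on $G$, define a function on $T$ by $\cL_\psi h=\sum_v(h\circ\psi_v)\abs{\psi_v'}^2$. A change of variables gives
\begin{equation}\label{eq:transfer}
\int_T\cL_\psi h=\int_Gh\Fill_\psi\le\Emb(\psi)\int_Gh .
\end{equation}
In particular, $\Dir(\psi)=\int_T\cL_\psi1$.

For an invariant pseudo-metric on a space $Y$, the \emph{stable length} of $g$ is
\[
\tau_Y(g)=\lim_{m\to\infty}\frac{\dist(x,g^mx)}m=\inf_{m\ge1}\frac{\dist(x,g^mx)}m .
\]
It is independent of $x$ and depends only on the conjugacy class of $g$. We write $\tau$ for stable word length. A piecewise constant function $\rho\ge0$ on $G$ defines a pseudo-metric $\rho\alpha$ on $\wt G$, and we write $\tau_\rho$ for its stable length.

A \emph{weighted curve} is a finite formal sum $c=\sum w_ig_i$ of conjugacy classes, with $w_i\ge0$. We extend functions on conjugacy classes linearly to weighted curves. The \emph{extremal length} of $c$ is
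\[
\EL_G[c]=\sup_\rho\frac{\tau_\rho(c)^2}{\int_G\rho^2}.
\]
This is the definition proposed in \cite{T16} for graphs that generate a group. There is a constant $C=C(G,S)$ with
\begin{equation}\label{eq:EL}
C^{-1}\tau(c)^2\le\EL_G[c]\le C\tau(c)^2 .
\end{equation}
Indeed, $\wt G$ is quasi-isometric to $\Lambda$. For the lower bound take $\rho=1$. For the upper bound, note that an edge $e$ has $\rho$-length at most $(\alpha(e)\int_G\rho^2)^{1/2}$.

\section{Stretch factors and embedding energy}\label{sec:stretch}

\subsection{Stretch factors of bands and curves}

Set
\[
E_n(g)=\Bigl(\sum_{v\in X_n}\ell(g|_v)^2\Bigr)^{1/2},\qquad
\beta_n=\limsup_{\ell(g)\to\infty}\frac{E_n(g)^2}{\ell(g)^2}.
\]
The family $y_v(g)=g|_v$ has $D_y(g,gh)=E_n(h)$, so $E_n$ is symmetric and subadditive. The number $\beta_n$ does not depend on the representatives $\phi_v$. Changing $S$ changes it by a factor bounded independently of $n$.

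\begin{definition}
We say that $f$ \emph{loosens bands} if $\beta_n\to0$. We say that $f$ \emph{loosens curves} if for every $\eps>0$ there is an $n$ with $R_n\tau\le\eps\tau$.
\end{definition}

Neither property depends on $S$. We will prove Theorem~\ref{thm:main} by the chain
\[
(1)\ \Longrightarrow\ \text{loosens bands}\ \Longrightarrow\ \text{each of (2)--(5)}\ \Longrightarrow\ \text{loosens curves}\ \Longrightarrow\ (1).
\]

\begin{lemma}\label{lem:coarse}
Let $\Lambda$ act properly, cocompactly and isometrically on a geodesic space $Y$. There is a constant $A=A(Y,S)$ with the following property. If a pull-back family $y_v\colon Y\to Y$ of level $n$ satisfies $D_y\le\eps\dist+C$ for some $C$, then $\beta_n\le A\eps^2$.
\end{lemma}

\begin{proof}
Fix $o\in Y$. Since $y_v(go)=g|_v\,y_{v\cdot g}(o)$,
\[
\dist(o,g|_vo)\le\dist\bigl(y_v(o),y_v(go)\bigr)+2\max_w\dist(o,y_w(o)).
\]
Take the $\ell^2$ norm over $v$. The orbit map $\Lambda\to Y$ is a quasi-isometry, and additive constants do not affect $\beta_n$.
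\end{proof}

\begin{lemma}\label{lem:stable}
If a pull-back family $y_v\colon Y\to Z$ of level $n$ satisfies $D_y\le\theta\dist+C$, then $R_n\tau_Z\le\theta\tau_Y$.
\end{lemma}

\begin{proof}
Let $m$ be a multiple of all cycle lengths of $g$ on $X_n$. If $v$ lies on a cycle of length $k$ and $\delta=g^k|_v$, then $y_v(g^mx)=\delta^{m/k}y_v(x)$. This point is at distance at least $(m/k)\tau_Z(\delta)$ from $y_v(x)$. Summing over the $k$ points of each cycle gives
\[
m^2R_n\tau_Z(g)^2\le\bigl(\theta\dist(x,g^mx)+C\bigr)^2 .
\]
Divide by $m^2$ and let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:dir}
For any $\psi\colon f^{-n}(T)\to G$ and $\eta>0$, there is a map $\hat\psi\colon f^{-n}(T)\to G$ with
\[
\Emb(\hat\psi)\le\frac{\Dir(\psi)}{\min_{e\subset G}\alpha(e)}+\eta .
\]
\end{lemma}

\begin{proof}
Put $F=\Fill_\psi+\eta$. Let $h$ be the homeomorphism of $G$ that fixes the vertices and has derivative $a_e/F$ on each edge $e$, where $a_e=\alpha(e)/\int_eF^{-1}$. It lifts equivariantly to $\wt G$. The map $\hat\psi=h\circ\psi$ has $\Fill_{\hat\psi}(h(y))=h'(y)\Fill_\psi(y)\le a_e$ on $e$. By Cauchy--Schwarz, $a_e\le\alpha(e)^{-1}\int_eF$.
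\end{proof}

\subsection{From bands to certificates}

\begin{proposition}\label{prop:family}
If $f$ loosens bands, then conditions (2), (3) and (4) of Theorem~\ref{thm:main} hold.
\end{proposition}

\begin{proof}
Condition (4) is immediate, and it implies (3).

For (2), let $G$ be the rose with one petal of length $1$ for each element of $S$. Fix $0<\eps<1/(2\abs S)$. Choose $n$ with $\beta_n<\eps$. Then choose $L$ so large that $E_n(b)^2\le\eps L^2$ for all $b$ in
\[
B=\{b\in\Lambda:0<\ell(b)\le L\}.
\]
Consider the vectors $p=(p_b)_{b\in B}$ whose entries are positive integer multiples of $1/\abs B$ and have sum at most $2$. There are finitely many of them. For each, let $T_p$ be the rose with petals $b\in B$ of lengths
\[
\alpha(b)=\frac{L^2}{\abs S\,p_b}.
\]

Define $\psi\colon f^{-n}(T_p)\to G$ on vertices by $\psi_v(g)=g|_v$. Extend it equivariantly over the edges by geodesics of constant speed. Then
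\[
\Dir(\psi)=\sum_{b\in B}\frac{E_n(b)^2}{\alpha(b)}\le2\eps\abs S<1 .
\]
Lemma~\ref{lem:dir} gives a map with embedding energy less than $1$.

It remains to show that the $T_p$ support $G$. Let $c=\sum w_ig_i$. By \eqref{eq:EL} we may assume $\tau(c)>0$. For $m\ge1$, cut a shortest word for $g_i^m$ into $\lceil\ell(g_i^m)/L\rceil$ blocks from $B$, and give each block weight $w_i/m$. Let $x_b$ be the total weight of the blocks equal to $b$, and let $x=\sum_bx_b$. Then $x\to\tau(c)/L$ as $m\to\infty$.

Rounding up the numbers $x_b/x$ gives one of our vectors $p$ with $p_b\ge x_b/x$ for all $b$. For any $\rho$ on $T_p$ we have $\tau_\rho(c)\le\sum_bx_b\int_b\rho$. By Cauchy--Schwarz,
\[
\EL_{T_p}[c]\le\sum_bx_b^2\,\alpha(b)\le\frac{L^2x^2}{\abs S}.
\]
Letting $m\to\infty$, we get $\min_p\EL_{T_p}[c]\le\tau(c)^2/\abs S$. Taking $\rho=1$ on $G$ shows that this is at most $\EL_G[c]$.
\end{proof}

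\begin{proposition}\label{prop:one}
If $f$ loosens bands, then condition (5) of Theorem~\ref{thm:main} holds.
\end{proposition}

\begin{proof}
We first build an adapted length function in the usual way, and then approximate it by a word length.

Use compositions of level-one representatives at every level, so that $\sum_{v\in X_1}E_k(g|_v)^2=E_{k+1}(g)^2$ and $E_0=\ell$. Choose $n$, $0<\theta<1$ and $C$ with $E_n\le\theta^n(\ell+C)$. Put
\[
N(g)=\Bigl(\sum_{k=0}^{n-1}\theta^{-2k}E_k(g)^2\Bigr)^{1/2}.
\]
This function is symmetric and subadditive, and $N\ge\ell$. Moreover,
\begin{equation}\label{eq:adapted}
\sum_{v\in X_1}N(g|_v)^2=\theta^2\bigl(N(g)^2-\ell(g)^2+\theta^{-2n}E_n(g)^2\bigr)\le\bigl(\theta N(g)+C\bigr)^2 .
\end{equation}

Choose $M\ge\max_SN$ so large that $\theta_1=\theta+2C/M<1$. The finite set $B=\{g:N(g)\le M\}$ generates $\Lambda$. By \eqref{eq:adapted}, it contains the level-one sections of its elements. Let $\norm g$ be the minimum of $\sum_iN(b_i)$ over factorizations $g=b_1\cdots b_m$ with $b_i\in B$.

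Take a minimizing factorization with $m$ least. Then $N(b_i)+N(b_{i+1})>M$ for each $i$, since otherwise we could merge two factors. Hence $m\le2\norm g/M+1$. Each section of $g$ is a product of sections of the $b_i$, so Minkowski's inequality and \eqref{eq:adapted} give
\[
\Bigl(\sum_{v\in X_1}\norm{g|_v}^2\Bigr)^{1/2}\le\sum_i\bigl(\theta N(b_i)+C\bigr)\le\theta_1\norm g+C .
\]

Finally, let $S'=\{g:\norm g\le M'+M\}$, with word length $\ell'$. Grouping consecutive factors shows that
\[
\frac{\norm g}{M'+M}\le\ell'(g)\le\frac{\norm g}{M'}+1 .
\]
So for the generating set $S'$ we have $\beta_1\le\theta_1^2(1+M/M')^2$. This is less than $1$ for large $M'$, and then \eqref{eq:band} holds with $n=1$ for all large $L$.
\end{proof}

\subsection{From certificates to curves}

\begin{proposition}\label{prop:curves}
Each of conditions (2)--(5) of Theorem~\ref{thm:main} implies that $f$ loosens curves.
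\end{proposition}

\begin{proof}
Conditions (4) and (5) imply (3). Assume (3), and let $\theta<1$ be the maximum of $E_n(g)/L$ over the finitely many $g$ of length $L$. Cutting a shortest word into blocks of length $L$ and a remainder gives $E_n\le\theta\ell+C$. Lemma~\ref{lem:stable} gives $R_n\tau\le\theta\tau$, and so $R_{kn}\tau\le\theta^k\tau$.

Now assume (2), and let $\theta=\max_j\Emb(\psi^j)<1$. For a non-negative function $F$ on conjugacy classes, let $\norm F$ be the least constant such that $F(c)\le\norm F\EL_G[c]^{1/2}$ for all $c$. We claim that
\begin{equation}\label{eq:contract}
\norm{R_nF}\le\theta^{1/2}\norm F
\end{equation}
whenever $\norm F$ is finite.

Given $c=\sum w_ig_i$, assign to each lift $\delta$ of $g_i$ the number $t_\delta=F(\delta)/(\deg\delta\cdot R_nF(g_i))$, or $0$ if the denominator vanishes. Put $c'=\sum_iw_i\sum_\delta t_\delta\,\delta$. Then $F(c')=R_nF(c)$, and $\sum_\delta t_\delta^2\deg\delta\le1$ for each $i$.

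Choose $j$ with $\EL_{T_j}[c]\le\EL_G[c]$, and write $\psi=\psi^j$. Given $\rho$ on $G$, let $\rho'=(\cL_\psi\rho^2)^{1/2}$ on $T_j$. By Minkowski's inequality along paths, $D_\psi$ computed with $\rho$ is at most the $\rho'$-distance. So $R_n\tau_\rho\le\tau_{\rho'}$ by Lemma~\ref{lem:stable}. Using Cauchy--Schwarz and then \eqref{eq:transfer},
\[
\tau_\rho(c')^2\le R_n\tau_\rho(c)^2\le\tau_{\rho'}(c)^2\le\EL_{T_j}[c]\int_{T_j}\rho'^2\le\theta\EL_G[c]\int_G\rho^2 .
\]
Thus $\EL_G[c']\le\theta\EL_G[c]$, which proves \eqref{eq:contract}.

By \eqref{eq:EL}, $\norm\tau$ is finite. Iterating \eqref{eq:contract} and using \eqref{eq:EL} again gives $R_{kn}\tau\le C\theta^{k/2}\tau$, with $C$ independent of $k$.
\end{proof}

\section{Dynamics}\label{sec:dynamics}

In this section $f$ is a rational map. Then $U$ is the unit disk, the branches are holomorphic, and $O$ has finite hyperbolic area. We write $\norm{D\phi}$ for the norm of the derivative in the hyperbolic metric.

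\subsection{Pushing forward area}

For a $\Lambda$-invariant function $h$ on $U$, define invariant functions
\[
\cL h=\sum_{v\in X_1}(h\circ\phi_v)\norm{D\phi_v}^2,\qquad
u_n=\cL^n1=\sum_{v\in X_n}\norm{D\phi_v}^2 .
\]
The measure $u_n\,dA$ on $O$ is the push-forward of hyperbolic area by $f^n$. That is,
\begin{equation}\label{eq:area}
\int_Ku_n\,dA=\Area(f^{-n}(K))\qquad\text{for Borel sets }K\subset O .
\end{equation}

\begin{lemma}\label{lem:cauchy}
There is an absolute constant $C$ such that, for all $n$ and all $x\in U$,
\[
u_n(x)+\abs{\nabla u_n(x)}\le C\int_{B(x,1)}u_n\,dA .
\]
\end{lemma}

\begin{proof}
It suffices to prove this for each summand $\norm{D\phi}^2$. Normalize by isometries so that $x=\phi(x)=0$. Then
\[
\norm{D\phi(z)}=\abs{\phi'(z)}\frac{1-\abs z^2}{1-\abs{\phi(z)}^2}.
\]
By the Schwarz lemma, the fraction is bounded above and below on $B(0,1)$, and it is $1+O(\abs z^2)$ at $0$. So the left side is bounded by a multiple of $\abs{\phi'(0)}^2+\abs{\phi''(0)}^2$. The Cauchy estimates bound this by a multiple of the integral of $\abs{\phi'}^2$ over $B(0,1)$.
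\end{proof}

\subsection{Maps with a periodic branch point}

\begin{proposition}\label{prop:noncompact}
Let $f$ be rational with $P_\infty\neq\emptyset$, and let $G$ be an elastic spine. Then there are maps $f^{-n}(G)\to G$ whose embedding energies tend to $0$ as $n\to\infty$. Moreover, $f$ loosens bands.
\end{proposition}

\begin{proof}
Finite groups fix points both in $U$ and in the tree $\wt G$. So there is an equivariant Lipschitz map $\iota\colon\wt G\to U$. Working cell by cell in an invariant triangulation of $U$, we also get an equivariant locally Lipschitz map $r\colon U\to\wt G$. At level $n$, set $\psi_v=r\phi_v\iota$ on vertices, and extend over edges by geodesics of constant speed. This is a map $\psi\colon f^{-n}(G)\to G$.

Let $K\subset O$ be the image of the closed $1$-neighborhood of $\iota(\wt G)$. It is compact. The points of $P_\infty$ fall into superattracting cycles, so $P_\infty$ has a forward-invariant open neighborhood disjoint from $K$. Hence all the sets $f^{-n}(K)$ lie in one compact subset of $O$. Over that subset, the local Lipschitz constant of $r$ is bounded. Lemma~\ref{lem:cauchy} and \eqref{eq:area} now give
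\[
\sup_G\cL_\psi1\le C_1\sup_{\iota(\wt G)}u_n\le C_2\Area(f^{-n}(K)),
\]
with constants independent of $n$.

The Julia set of a post-critically finite map with non-empty Fatou set has area zero (see \cite[Theorem 3.9]{McM}). Every other orbit converges to a cycle in $P_\infty$. So $\Area(f^{-n}(K))\to0$ by dominated convergence.

It follows that $\Dir(\psi)\to0$, and Lemma~\ref{lem:dir} gives the first claim. Also $D_\psi\le(\sup\cL_\psi1)^{1/2}\dist$, so Lemma~\ref{lem:coarse} gives the second.
\end{proof}

\subsection{Maps whose Julia set is the sphere}

Now suppose that $P_\infty=\emptyset$. Then $O$ is compact and the Julia set is the whole sphere, so every backward orbit is dense \cite{Mil}. We first recall the construction of the invariant density.

\begin{lemma}\label{lem:density}
There is a continuous $\Lambda$-invariant function $u\ge0$ on $U$ with $\cL u=u$ that is positive off $\pi^{-1}(P)$.
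\end{lemma}

\begin{proof}
By \eqref{eq:area}, $\int_Ou_n\,dA=\Area(O)$. By Lemma~\ref{lem:cauchy}, the $u_n$ are uniformly bounded and uniformly Lipschitz. So a subsequence of the averages $\frac1N\sum_{n<N}u_n$ converges uniformly. The limit $u$ satisfies $\cL u=u$ and $\int_Ou\,dA=\Area(O)$.

Suppose that $u(x)=0$ with $\pi(x)\notin P$. Every branch $\phi$ has non-zero derivative at $x$, because $f^n\pi\phi=\pi$. From $\cL^nu=u$ we get $u(\phi(x))=0$. So $u$ vanishes over the whole backward orbit of $\pi(x)$, and hence everywhere. This is a contradiction.
\end{proof}

Let $\dist_u$ be the path metric on $U$ with length element $\sqrt u\,ds$, where $ds$ is hyperbolic length. The zeros of $u$ are isolated, so $\dist_u$ is a metric and induces the usual topology. The group $\Lambda$ acts properly, cocompactly and isometrically. Hence the metric is proper and geodesic, by the Hopf--Rinow theorem.

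Let $D_n$ be the pseudo-metric $D_\phi$ of the level-$n$ branches, computed with $\dist_u$. For any smooth path $\gamma$, Minkowski's inequality gives
\[
\Bigl(\sum_{v\in X_1}\Bigl(\int_{\phi_v\circ\gamma}\sqrt u\,ds\Bigr)^2\Bigr)^{1/2}\le\int_\gamma\sqrt{\cL u}\,ds=\int_\gamma\sqrt u\,ds .
\]
So $D_1\le\dist_u$. Composing branches gives
\begin{equation}\label{eq:compose}
D_{n+m}(x,y)^2=\sum_{v\in X_m}D_n\bigl(\phi_v(x),\phi_v(y)\bigr)^2 .
\end{equation}
Therefore $\dist_u=D_0\ge D_1\ge D_2\ge\cdots$.

\begin{lemma}\label{lem:rigid}
Suppose that for some $x\ne y$ we have $D_n(x,y)=\dist_u(x,y)$ for all $n$. Then $f$ is of Latt\`es type.
\end{lemma}

\begin{proof}
Let $\gamma\colon[0,l]\to U$ be a unit-speed $\dist_u$-geodesic from $x$ to $y$.

\emph{Step 1: every lift of $\gamma$ has constant speed and is a geodesic.} Fix $n$. For $s\le t$, let $a(s,t)\in\RR^{X_n}$ be the vector with entries $\dist_u(\phi_v\gamma(s),\phi_v\gamma(t))$. Its Euclidean norm is at most $t-s$, and $a(0,l)$ has norm exactly $l$. Entry by entry,
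\[
a(0,l)\le a(0,s)+a(s,t)+a(t,l).
\]
So equality holds here and in the triangle inequality for the Euclidean norm. This forces $a(s,t)=\frac{t-s}{l}\,a(0,l)$. Thus each branch $\phi$, of any level $n\ge0$, has a constant $\sigma_\phi$ with
\begin{equation}\label{eq:speed}
\dist_u\bigl(\phi\gamma(s),\phi\gamma(t)\bigr)=\sigma_\phi\abs{s-t}.
\end{equation}

\emph{Step 2: the branches are affine in a common coordinate.} Choose a repelling periodic point outside $P$, and normalize so that $0\in U$ lies over it. There is a branch $\chi$ with $\chi(0)=0$ whose derivative $\mu=\chi'(0)$ satisfies $0<\abs\mu<1$. By the Schwarz lemma, the iterates $\chi^m$ converge to $0$ locally uniformly. By Koenigs' theorem,
\[
\kappa=\lim_{m\to\infty}\mu^{-m}\chi^m
\]
is a non-constant holomorphic function on $U$.

Since $u$ is continuous and positive at $0$, the ratio $\dist_u(z,w)/\abs{z-w}$ has a positive limit as $z,w\to0$. Apply \eqref{eq:speed} to the branch $\chi^m\phi$, divide by $\abs\mu^m$, and let $m\to\infty$. We obtain
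\[
\abs{\kappa\phi\gamma(s)-\kappa\phi\gamma(t)}=\sigma'_\phi\abs{s-t}
\]
for some constant $\sigma'_\phi$. Hence $\kappa\phi\gamma\colon[0,l]\to\CC$ is an affine function. It is not constant, because $\kappa\phi$ is a non-constant holomorphic function and $\gamma$ is injective.

This applies in particular to $\phi=\mathrm{id}$. So for each $\phi$ there is an invertible complex affine map $A_\phi$ with $\kappa\phi=A_\phi\kappa$ along $\gamma$. By the identity theorem,
\begin{equation}\label{eq:affine}
\kappa\circ\phi=A_\phi\circ\kappa\qquad\text{on }U .
\end{equation}

\emph{Step 3: local degrees.} The elements of $\Lambda$ are the branches of level $0$. So \eqref{eq:affine} shows that the local degree $\deg_\zeta\kappa$ depends only on $\pi(\zeta)$. Define
\[
\nu_0(\pi(\zeta))=\frac{\nu(\pi(\zeta))}{\deg_\zeta\kappa}.
\]
This is a positive rational number. Since $O$ is compact, it equals $1$ off a finite set.

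Given $z\in S^2$, choose $\zeta$ over $f(z)$ and a branch $\phi$ of level $1$ with $\pi\phi(\zeta)=z$. Comparing local degrees at $\zeta$ in $\pi=f\pi\phi$ and in \eqref{eq:affine} gives
\[
\nu(f(z))=\deg_zf\cdot\nu(z)\cdot\deg_\zeta\phi,\qquad
\deg_\zeta\kappa=\deg_{\phi(\zeta)}\kappa\cdot\deg_\zeta\phi .
\]
Dividing, we get $\nu_0(f(z))=\nu_0(z)\deg_zf$. Every $z$ has an iterated preimage $w$ with $\nu_0(w)=1$, say $f^n(w)=z$. Then $\nu_0(z)=\deg_wf^n$ is an integer. So $f$ is of Latt\`es type.
\end{proof}

\begin{proposition}\label{prop:compact}
If $f$ is rational, $P_\infty=\emptyset$, and $f$ is not of Latt\`es type, then $f$ loosens bands.
\end{proposition}

\begin{proof}
The set of pairs with $\dist_u(x,y)=1$ is compact modulo $\Lambda$. Its open subsets $\{D_n<1\}$ increase with $n$, and they cover it by Lemma~\ref{lem:rigid}. So there are $n$ and $\theta<1$ with $D_n\le\theta$ on all such pairs.

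Cutting a geodesic into unit pieces and a remainder gives $D_n\le\theta\dist_u+1$. By \eqref{eq:compose} and Minkowski's inequality,
\[
D_{(k+1)n}\le\theta D_{kn}+d^{kn/2}.
\]
By induction and monotonicity, $D_m\le\theta^k\dist_u+C_k$ for all $m\ge kn$. Lemma~\ref{lem:coarse} gives $\beta_m\le A\theta^{2k}$ for these $m$.
\end{proof}

\section{Rational maps}\label{sec:rational}

We return to a general branched self-cover $f$.

\subsection{Ruling out obstructions}

Let $\gamma_1,\dots,\gamma_k$ be disjoint, pairwise non-homotopic simple closed curves in $S^2\setminus P$, each with at least two points of $P$ on either side. Their \emph{Thurston matrix} has entries $M_{ij}=\sum1/\deg\delta$, where the sum is over the components $\delta$ of $f^{-1}(\gamma_j)$ that are homotopic to $\gamma_i$ in $S^2\setminus P$.

\begin{citethm}[W.~Thurston; Douady--Hubbard \cite{DH}; with marked points, Buff--Cui--Tan \cite{BCT}]\label{thm:wt}
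Suppose that the minimal orbifold of $f$ does not have signature $(2,2,2,2)$, and that every Thurston matrix of $f$ has spectral radius less than $1$. Then $f\colon(S^2,P)\to(S^2,P)$ is equivalent to a rational map.
\end{citethm}

The maps excluded here are of Latt\`es type \cite[Section 9]{DH}.

\begin{lemma}\label{lem:lattes}
A map of Latt\`es type does not loosen curves.
\end{lemma}

\begin{proof}
Let $\nu_0$ be as in the definition. Its existence rules out periodic branch points, so every backward orbit is infinite. Hence each $\nu_0(z)$ has the form $\deg_wf^n$ with $f^n(w)=z$, and $\nu_0$ divides $\nu$.

The map $f$ is a self-covering of the orbifold $(S^2,\nu_0)$, which therefore has Euler characteristic $0$. Its fundamental group $\Lambda_0$ is a plane crystallographic group. The natural surjection $\Lambda\to\Lambda_0$ takes lifts to lifts of the same degree. Give $\Lambda_0$ the image of $S$ as generating set, with word length $\ell_0$ and stable length $\tau_0$. On the translation lattice $H\subset\Lambda_0$, the function $\tau_0$ is comparable to the Euclidean norm.

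The branches for this orbifold are homeomorphisms of the plane. So for $v\in X_n$, the map $g\mapsto g|_v=\phi_vg\phi_v^{-1}$ is an isomorphism from the stabilizer of $v$, of index $d^n$, onto $\Lambda_0$. It preserves translations, since these are the elements with finitely many conjugates. It therefore maps a sublattice of index $d^n$ in $H$ onto $H$. It does so by a linear map $B_v$ with $\abs{\det B_v}=d^{-n}$.

Suppose that $R_n\tau\le\eps\tau$ on $\Lambda$. Let $t\in H$ act trivially on $X_n$. Choose $g\in\Lambda$ over $t^m$ with $\ell(g)=\ell_0(t^m)$. Then
\[
m^2\sum_v\tau_0(B_vt)^2\le R_n\tau(g)^2\le\eps^2\ell_0(t^m)^2 .
\]
Letting $m\to\infty$ gives $\sum_v\abs{B_vt}^2\le C\eps^2\abs t^2$, where $C$ is independent of $n$. Such $t$ form a lattice, so this holds for all $t\in\RR^2$. For an orthonormal basis $e_1,e_2$ we get
\[
2=2\sum_v\abs{\det B_v}\le\sum_v\bigl(\abs{B_ve_1}^2+\abs{B_ve_2}^2\bigr)\le2C\eps^2 .
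\]
So $\eps$ cannot be arbitrarily small.
\end{proof}

\begin{proposition}\label{prop:unobstructed}
If $f$ loosens curves, then $f$ is equivalent to a rational map and is not of Latt\`es type.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lattes} and Theorem~\ref{thm:wt}, it suffices to bound the spectral radius of each Thurston matrix $M$. Each $\gamma_i$ represents a hyperbolic element of the Fuchsian group $\Lambda$, so $t_i=\tau(\gamma_i)^2$ is positive. Choose $n$ with $R_n\tau\le\tau/2$. Discarding the lifts that leave the family at some stage gives
\[
\sum_it_i(M^n)_{ij}\le R_n\tau(\gamma_j)^2\le t_j/4 .
\]
So $M^n$ has spectral radius at most $1/4$.
\end{proof}

\subsection{Characterizing rational maps}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (1). Loosening bands is invariant under equivalence, so we may take $f$ to be rational. It loosens bands by Proposition~\ref{prop:noncompact} or Proposition~\ref{prop:compact}. Propositions~\ref{prop:family} and~\ref{prop:one} then give (2)--(5). Each of these implies (1), by Propositions~\ref{prop:curves} and~\ref{prop:unobstructed}.
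\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Proposition~\ref{prop:noncompact} shows that (1) implies (3). Spines exist when $P_\infty\neq\emptyset$, so (3) implies (2).

Assume (2). The family $\{G\}$ supports $G$, so by Theorem~\ref{thm:main} we may take $f$ to be rational. Suppose that $P_\infty=\emptyset$. We will contradict the conservation of area.

Let $\psi^{(k)}$ be the $k$-fold composite of $\psi$, of level $kn$. Its transfer operator is $\cL_\psi^k$, so \eqref{eq:transfer} gives $\Dir(\psi^{(k)})\le\Emb(\psi)^k\int_G1\to0$. By Cauchy--Schwarz on each edge of a connecting path,
\begin{equation}\label{eq:collapse}
D_{\psi^{(k)}}(x,x')\to0\qquad\text{for all vertices }x,x'\in\wt G .
\end{equation}

Choose a torsion-free subgroup $\Lambda'\subset\Lambda$ of finite index. Give the closed surface $\Sigma=U/\Lambda'$ a one-vertex triangulation with ordered simplices, and lift it to $U$, with vertex set $\Lambda'x_0$. Fix a vertex $o\in\wt G$ and an equivariant Lipschitz map $\iota\colon\wt G\to U$. For $v\in X_{kn}$ and $g\in\Lambda'$, put
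\[
\Psi_v(gx_0)=\iota\psi^{(k)}_v(go).
\]
Extend $\Psi_v$ to $U$ by mapping each triangle to the geodesic triangle spanned by the images of its vertices, using barycentric coordinates.

Both $(\Psi_v)$ and $(\phi_v)$ satisfy the pull-back relation for $g\in\Lambda'$, and so does the geodesic homotopy between them. Hence the sum over $v$ of the pulled-back area forms descends to $\Sigma$ throughout the homotopy. Stokes' theorem and \eqref{eq:area} give
\[
\int_\Sigma\sum_v\Psi_v^*\,dA=\int_\Sigma\sum_v\phi_v^*\,dA=[\Lambda:\Lambda']\Area(O).
\]
The area of a hyperbolic triangle is at most the sum of the squares of its sides. So the left side is bounded by a constant times a sum of terms $D_{\psi^{(k)}}(go,g'o)^2$, over a fixed finite set of pairs $g,g'$. By \eqref{eq:collapse} it tends to $0$, a contradiction.
\end{proof}

\subsection{Extensions and questions}

\begin{remark}
The iterated monodromy group of $f$ is a quotient of $\Lambda$. Lifting shortest words shows that $\beta_n\to0$ holds there whenever it holds in $\Lambda$. By H\"older's inequality, contraction at a fixed level persists when the exponent $2$ is lowered slightly. So the critical exponent $p_c$ of \cite{MNZ} is strictly less than $2$ for every post-critically finite rational map other than a Latt\`es map, including those of conformal dimension $2$.
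\end{remark}

Our proof uses compactness in Proposition~\ref{prop:compact}. It gives no bound on the size of a certificate, and the price of taking $n=1$ may be a large generating set.

\begin{question}
For a fixed generating set, how do the least $n$ and $L$ in \eqref{eq:band} grow with the complexity of $f$?
\end{question}

\begin{question}
Can the invariant conformal structure be constructed directly from \eqref{eq:band}, without Theorem~\ref{thm:wt}?
\end{question}

\end{document}
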